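# Generic nondegeneracy of spectral edges for discrete Schrödinger operators with one long period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the spectral edges conjecture for the discrete Schrödinger operator on $\mathbb Z^d$ for all but finitely many rectangular period lattices in each dimension. One long period suffices, the other periods are arbitrary, and only the potential varies. For a generic potential, every spectral edge belongs to a single band, and every critical point of a simple band is nondegenerate. The proof turns a persistent degeneracy into a solution with values in the singular $2\times2$ matrices, and excludes such solutions by dimension counts.

## 1. Introduction

Effective masses, Green's function asymptotics and Liouville theorems for periodic media rest on the assumption that the dispersion relation is parabolic at the ends of the spectral gaps. The standard discrete model is the operator
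$$(Hu)(x)=\sum_{a=1}^d\big(u(x+e_a)+u(x-e_a)\big)+V(x)u(x)$$
on $\ell^2(\mathbb Z^d)$, where the real potential $V$ is periodic under $q_1\mathbb Z\oplus\dots\oplus q_d\mathbb Z$. On Bloch functions with quasimomentum $k$, it acts as a Hermitian matrix $H(k)$ of size $N=q_1\cdots q_d$. The eigenvalues $\lambda_1(k)\le\dots\le\lambda_N(k)$ are the ***band functions***. Their ranges make up the spectrum, whose boundary points are the ***spectral edges***.

The ***spectral edges conjecture*** [Kuc16, Conjecture 5.25], [DKS20] predicts that, for generic $V$, each edge is attained by one band, at isolated points, with nondegenerate Hessian.

For operators on $\mathbb R^d$, the first assertion is due to Klopp and Ralston [KR00], and the conjecture was recently proved by Tao and Yang [TY26]. In the discrete setting only finitely many perturbations are available, and they may be too few. Filonov and Kachkovskiy [FK18] observed that a checkerboard potential on $\mathbb Z^2$ with values $V_0\ne V_1$ has the bands
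$$\tfrac12(V_0+V_1)\pm\sqrt{\tfrac14(V_0-V_1)^2+4(\cos k_1+\cos k_2)^2},$$
whose inner edges are attained along curves. The period lattice of this example is not rectangular.

There are bounds on the size of the set where an edge is attained [Liu22, FK22, FLL25], but they do not control the Hessian. The conjecture is known for a two-atom graph with generic edge weights [DKS20], and for two families of graphs on which all critical points are points of symmetry [FS25]. Faust and Sottile [FS25] raise the question of which graphs satisfy it when only the potential varies. Our main result answers this for $\mathbb Z^d$ with rectangular periods, up to finitely many cases for each $d$.

**Theorem A** (Theorem 4.4). *For every $d$ there is a number $q_0$ with the following property. If $\max_a q_a\ge q_0$, then for all $V$ outside a proper algebraic subset of $\mathbb R^N$:*

1. ***Simplicity:*** *Every spectral edge is attained by a single band function.*
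2. ***Nondegeneracy:*** *If $\lambda_j(k)$ is a simple eigenvalue of $H(k)$ and $\nabla\lambda_j(k)=0$, then the Hessian of $\lambda_j$ at $k$ is invertible.*

*In particular, each edge is attained at finitely many quasimomenta, with definite Hessian.*

Thus the theorem covers thin cells such as $2\times q$ and $3\times3\times q$ as well as large cubes. We do not settle the finitely many remaining lattices, and the value of $q_0$ given by the proof is very large.

The key condition concerns the normalized eigenfunction $\psi_k$ of a simple eigenvalue $\lambda$. A degeneracy that survives perturbation of $V$ gives a direction $\xi\neq0$ in which
$$\partial_\xi\lambda=0\qquad\text{and}\qquad\partial_\xi|\psi_k(x)|^2=0\quad\text{for every site }x.\tag{1.1}$$
This is automatic at ***corners***, where all Floquet multipliers are $\pm1$. Elsewhere it is very restrictive.

**Theorem B** (Theorem 3.6). *Fix $d$ and $c$. Suppose that all periods are at least $3$, that one of them is sufficiently large, and that $k$ is not a corner. Then the potentials for which $0$ is a simple eigenvalue of $H(k)$ satisfying (1.1) for some $\xi\ne0$ lie in an algebraic set of codimension greater than $c$.*

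The proof has two ingredients. The first is a classification of solutions on a long strip (Proposition 3.1). It uses the Zariski closure of the group generated by the transfer matrices, a tool from Goldsheid's work on Lyapunov exponents [Gol95], and it suffices when exactly one period is long. The second ingredient handles several long periods. We send part of the potential to infinity, which leaves a grid of strips, and we count parameters on this grid.

At corners we solve the eigenvalue equation for $V$, obtain an irreducible incidence variety, and test nondegeneracy at one point. This technique is used for vertically parametrized polynomial systems in [FHP23, Section 3].

Theorem A does not extend to all lattices with a large cell. If $V$ depends only on $x_1+x_2$ modulo $q\ge2$ and takes $q$ distinct values, then $H(k)$ is diagonal on the line $k_1-k_2=\pi$, and the whole line is critical for every band (cf. [FK22]).

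Section 2 translates degeneracy into the existence of what we call null fields. Section 3 shows that these are generically trivial. Section 4 treats corners and proves Theorem A.

### Notation and conventions

A real potential is ***very general*** if its $N$ values are algebraically independent over $\mathbb Q$. Such potentials are dense, so a semialgebraic set that contains none of them lies in a proper algebraic subset [BCR98, §2.8]. We write $\operatorname{trdeg}_K$ for the transcendence degree of a family of complex numbers over a field $K$. A subspace of $\mathbb C^{2\times2}$ is ***isotropic*** if $\det$ vanishes on it. Such a subspace has dimension at most $2$, and its elements have a common right kernel vector or a common left kernel vector.

## 2. Preliminaries of periodic operators

### 2.1. Framework

A period $q_a=1$ adds $2\cos k_a$ to every band function. This affects neither multiplicities nor nondegeneracy, so we discard such directions.

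In a direction $l$ of period $2$, write a Bloch function as $e^{ik_lx_l}$ times a function that is $2$-periodic in $x_l$. The hopping in this direction then exchanges the two values of $x_l$ modulo $2$, with weight
$$w_l=2\cos k_l.\tag{2.1}$$
We treat these weights as variables in their own right.

Let $q_1\ge\dots\ge q_n\ge3$ be the remaining periods, where $n\ge1$, and let $p$ be the number of periods equal to $2$. Put
$$\Lambda=\mathbb Z^n\times\{0,1\}^p,\qquad \Gamma=q_1\mathbb Z\oplus\dots\oplus q_n\mathbb Z,\qquad T=\Lambda/\Gamma.$$
If $\sigma_l$ flips the $l$-th binary coordinate, the hopping operator is
$$(H_wu)(x)=\sum_{a=1}^n\big(u(x+e_a)+u(x-e_a)\big)+\sum_{l=1}^pw_l\,u(\sigma_lx).$$
It makes $T$ a connected simple graph with $N$ vertices and degree at most $2d$.

A function $u$ has ***multiplier*** $z\colon\Gamma\to\mathbb C^*$ if $u(x+\gamma)=z(\gamma)u(x)$ for all $\gamma\in\Gamma$. We identify the character $z$ with its values $z_a=z(q_ae_a)$, and $u$ with its values on fixed representatives of $T$. For $k\in\mathbb R^n$, let $H(k,w)$ be the restriction of $H_w+V$ to functions with multiplier $z(\gamma)=e^{ik\cdot\gamma}$. We call $k$ a corner if $z^2=1$. The eigenvalues are even in $k$, by complex conjugation, and even in each $w_l$, by multiplication with $(-1)^{x_l}$.

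We use two elementary facts.

**(F1)** A solution of $(H_w+V)u=0$ on $\Lambda$ that vanishes on two consecutive layers $\{x_1=j\}$ and $\{x_1=j+1\}$ is zero.

**(F2)** A matrix of rank $\varrho$ with at most $2d$ nonzero entries in each row and column has at most $4d^2\varrho$ nonzero entries. Indeed, each nonzero column has a nonzero entry in one of $\varrho$ rows that span the row space.

### 2.2. Simplicity of spectral edges

The following discrete analogue of [KR00] holds for all periods. Here $k$ is the original quasimomentum in $\mathbb R^d$.

**Lemma 2.1.** *For $V$ outside a proper algebraic set, no spectral edge is a multiple eigenvalue of any $H(k)$, and each edge is attained by a single band.*

*Proof.* We treat upper edges; lower edges are symmetric. The functions $E_j(V)=\max_k\lambda_j(k)$ are semialgebraic, so they are differentiable outside a proper algebraic set. Take $V$ outside this set.

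Let $E$ be an upper edge, and let $j$ be the number of bands contained in $(-\infty,E]$. Then $E=E_j(V)$, and all higher bands lie strictly above $E$. Let $\psi$ be a unit eigenvector of some $H(k)$ with eigenvalue $E$. For every real $W$, first-order perturbation theory gives
$$E_j(V+tW)\ge E+t\langle W\psi,\psi\rangle+o(t)\qquad(t\downarrow0).$$
Applying this to $W$ and $-W$ yields $|\psi(x)|^2=\partial E_j/\partial V(x)$ for all $x$.

If the eigenspace had dimension at least two, then for each $x$ it would contain a unit vector vanishing at $x$. All these derivatives would be zero, although their sum is $1$. So $E$ is simple. No lower band attains $E$, since $\lambda_{j-1}(k)=E$ would force $\lambda_j(k)=E$. ∎

### 2.3. Degenerate critical points and null fields

Let $\lambda$ be a simple eigenvalue of $H(k,w)$ with unit eigenvector $\psi$, and put $\rho_x=|\psi(x)|^2=\partial\lambda/\partial V(x)$. The next lemma is an algebraic form of the usual argument with Sard's theorem.

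**Lemma 2.2.** *Let $V$ be very general. Let $\theta$ consist of some of the variables $k_a,w_l$, and suppose that the remaining $z_a,w_l$ have algebraic values. Assume that $\nabla_\theta\lambda=0$. If the Hessian in $\theta$ is singular, or if some $w_l$ occurring in $\theta$ equals $2$, then there is a real direction $\xi\ne0$ in $\theta$-space with $\partial_\xi\rho_x=0$ for all $x$.*

*Proof.* Use $z_a$ in place of $k_a$. By implicit differentiation, the partial derivatives of $\lambda$ are rational functions of $(V,z,w,\lambda)$ over $\mathbb Q$. Extend $\partial/\partial V(x)$ from $\mathbb Q(V)$ to a derivation $\mathfrak d_x$ of $\mathbb C$. Applying it to $\nabla_\theta\lambda=0$ gives
$$\nabla_\theta\rho_x=-(\operatorname{Hess}_\theta\lambda)\,\mathfrak d_x\theta.$$
If the Hessian is singular, all these gradients lie in its column space. If $w_l=2$, then $\mathfrak d_xw_l=0$, and they lie in the span of the other columns. In both cases they span a proper subspace. They are real in the variables $(k,w)$, so a nonzero real vector annihilates them. ∎

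We now allow complex data. Fix $z\in(\mathbb C^*)^n$ and $w\in(\mathbb C^*)^p$, and put $K=\mathbb Q(z,w)$. For $\nu\in\mathbb C^p$, define invertible linear maps of $\mathbb C^{2\times2}$ by
$$X=\begin{pmatrix}\psi&\psi'\\ \chi&\chi'\end{pmatrix}\longmapsto\Theta_lX=w_lX+\nu_l\begin{pmatrix}0&\psi\\0&-\chi\end{pmatrix}.$$
They satisfy
$$\det\Theta_lX=w_l^2\det X-2w_l\nu_l\,\psi\chi.\tag{2.2}$$

**Definition 2.3.** A ***null field*** for $V\in\mathbb C^T$ consists of $v\in\mathbb C^n$, $\nu\in\mathbb C^p$ and $X\colon\Lambda\to\mathbb C^{2\times2}$ such that $\det X\equiv0$, $\psi\not\equiv0$, $\chi\not\equiv0$, and
$$X(x+\gamma)=\begin{pmatrix}z(\gamma)&0\\0&z(\gamma)^{-1}\end{pmatrix}X(x)\begin{pmatrix}1&v\cdot\gamma\\0&1\end{pmatrix},\tag{2.3}$$
$$\sum_a\big(X(x+e_a)+X(x-e_a)\big)+\sum_l\Theta_lX(\sigma_lx)+V(x)X(x)=0\tag{2.4}$$
for all $x\in\Lambda$ and $\gamma\in\Gamma$. It is ***trivial*** if $v=0$, $\nu=0$, and the second column of $X$ is a constant multiple of the first.

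**Lemma 2.4.** *Let $V,k,w$ be real with all $w_l\ne0$. If a simple eigenvalue $\lambda$ of $H(k,w)$ satisfies (1.1) for a real direction $\xi=(v,\dot w)\neq0$, then $V-\lambda$ has a nontrivial null field.*

*Proof.* Choose the unit eigenvector $\psi$ smoothly, as a function on $\Lambda$. Set
$$\psi'=-i\partial_\xi\psi,\qquad \chi=\overline\psi,\qquad \chi'=\overline{\psi'},\qquad \nu=-i\dot w.$$
Differentiating the Bloch condition gives (2.3), and differentiating the eigenvalue equation gives (2.4). Finally, $\det X=i\,\partial_\xi|\psi|^2=0$. ∎

## 3. Null fields for generic potentials

Fix $1\le r\le n$. We regard the first $r$ periods as long and write
$$\Lambda=\mathbb Z^r\times F,\qquad F=\mathbb Z^{n-r}\times\{0,1\}^p,\qquad\Gamma'=\bigoplus_{a>r}q_a\mathbb Z.$$
The cross-section $\bar F=F/\Gamma'$ is a connected simple graph with $M=2^pq_{r+1}\cdots q_n$ vertices.

### 3.1. Null fields on a strip

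For an edge $yy'$ of $F$, let $\Theta_{yy'}$ be $\Theta_l$ if $y'=\sigma_ly$, and the identity otherwise. Put $(AY)(y)=\sum_{y'\sim y}\Theta_{yy'}Y(y')$.

A null field on a strip of length $L$, with potentials $V_1,\dots,V_L\in\mathbb C^{\bar F}$, consists of $v$, $\nu$ and maps $X_0,\dots,X_{L+1}$ from $F$ to the singular matrices. We require $\psi\not\equiv0$, $\chi\not\equiv0$, the rule (2.3) for $\gamma\in\Gamma'$, and
$$X_{j+1}=-X_{j-1}-AX_j-V_jX_j\qquad(1\le j\le L).\tag{3.1}$$
There are no conditions at the two ends.

**Proposition 3.1.** *There is $L_0=L_0(d,M,c)\ge1$ such that the following holds. If $L\ge L_0$ and $\operatorname{trdeg}_K(V_1,\dots,V_L)\ge LM-c$, then every null field on the strip has $\nu=0$ and is of one of two types:*

- **(R)** *the second row is a constant multiple of the first;*
- **(C)** *the second column is a constant multiple of the first.*

*Proof.* **Step 1: An invariant set.** A *state* is a tuple $(z,w,v,\nu,X,Y)$, where $X$ and $Y$ are maps on $F$ obeying (2.3) for $\Gamma'$. States form an affine variety, with at most $d+8M$ coordinates besides $z$ and $w$. Each $W\in\mathbb C^{\bar F}$ defines an automorphism
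$$\mathcal T_W\colon(X,Y)\mapsto(Y,\,-X-AY-WY),$$
which fixes $z,w,v,\nu$.

Let $\mathcal Z_j$ be the set of states whose images under all products of at most $j$ such maps satisfy $\det X=\det Y=0$. These closed sets decrease, so they stabilize at some $\mathcal Z=\mathcal Z_\ell$ with $\ell\ge1$. Only finitely many cross-sections have a given size, so $\ell$ is bounded in terms of $d$ and $M$. We have $\mathcal T_W\mathcal Z\subseteq\mathcal Z$. The chain of closed sets $\mathcal T_W^j\mathcal Z$ also stabilizes, whence $\mathcal T_W\mathcal Z=\mathcal Z$.

Let $\eta_0$ be the state given by $(X_0,X_1)$, and suppose that $\eta_0\notin\mathcal Z$. Then no later state lies in $\mathcal Z$. Divide the strip into blocks of $\ell$ layers. The potentials of each block satisfy a nonzero polynomial equation over the field generated by $\eta_0$ and the earlier potentials. Hence
$$\operatorname{trdeg}_K(V_1,\dots,V_L)\le d+8M+LM-\lfloor L/\ell\rfloor.$$
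This is impossible for $L\ge L_0:=\ell(d+8M+c+1)$. Therefore $\eta_0\in\mathcal Z$.

**Step 2: Its symmetries.** Fix $z,w,v,\nu$, and let $G$ be the algebraic group of invertible linear maps of the pairs $(X,Y)$ that preserve the corresponding fibre of $\mathcal Z$. It contains
$$\mathcal T_W\mathcal T_0^{-1}\colon(X,Y)\mapsto(X,Y-WX),\qquad\mathcal T_0^{-1}\mathcal T_W\colon(X,Y)\mapsto(X+WY,Y).$$
So for each vertex $y$ of $\bar F$, it contains a copy of $\mathrm{SL}_2$ acting on the pair $(X(y),Y(y))$ alone.

The operators $B$ for which $(X,Y)\mapsto(X+BY,Y)$ lies in $G$ form a Zariski closed additive group, hence a vector space. This space contains $A$, as one sees by composing $\mathcal T_0$ with $(X,Y)\mapsto(-Y,X)$. Conjugation by diagonal elements of the groups $\mathrm{SL}_2$ shows that it contains
$$\tau A\tau=\sum_{yy'}\tau_y\tau_{y'}A_{yy'}\qquad\text{for all }\tau\in(\mathbb C^*)^{\bar F},$$
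where $A_{yy'}$ is the part of $A$ carried by one edge of $\bar F$. The monomials $\tau_y\tau_{y'}$ are distinct, so the space contains each $A_{yy'}$.

Thus the identity component $G^\circ$ contains the groups $\mathrm{SL}_2$. For each edge $yy'$ it also contains a *move* that fixes $Y$ and replaces $X(y)$ by $X(y)+\Theta_{yy'}Y(y')$.

**Step 3: Its structure.** For a state in $\mathcal Z$, the space $P_y=\operatorname{span}(X(y),Y(y))$ is isotropic, by the action of $\mathrm{SL}_2$. The orbit $G^\circ\eta_0$ is irreducible. Let $\eta$ lie in the dense open subset of this orbit where $\psi\not\equiv0$, $\chi\not\equiv0$, and each $\dim P_y$ takes its largest value. We claim that at $\eta$,
$$\Theta_{yy'}P_{y'}\subseteq P_y\qquad\text{for every edge }yy'\text{ of }F.\tag{3.2}$$

Take $0\ne Z\in\Theta_{yy'}P_{y'}$. After acting by $\mathrm{SL}_2$ at $y'$, we may assume that $Z=\Theta_{yy'}Y(y')$.

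- If $\dim P_y=2$, we can make $X(y)$ any nonzero element of $P_y$. The move then shows that $P_y+\mathbb CZ$ is isotropic, so $Z\in P_y$.
- If $\dim P_y\le1$, we can make $X(y)=0$. The move replaces $P_y$ by $P_y+\mathbb CZ$, and maximality gives $Z\in P_y$.

This proves (3.2). Exchanging $y$ and $y'$ shows that equality holds.

The maps $\Theta_{yy'}$ multiply the first column by a nonzero scalar, and $F$ is connected. Hence neither of the entries $\psi,\chi$ vanishes identically on any $P_y$, and neither does their product. Both $P_y$ and $\Theta_lP_y$ are isotropic, so (2.2) gives $\nu=0$. All the spaces $P_y$ are therefore equal.

It follows that the values of $\eta$ on $F$ span an isotropic subspace. This is a closed condition, so it also holds for $\eta_0$. Since $\nu=0$, the recursion (3.1) has scalar coefficients, and all $X_j$ take values in the same subspace. A common left kernel vector gives (R), and a common right kernel vector gives (C). ∎

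### 3.2. Degeneration to a grid

In §§3.2–3.3 we assume that $r\ge2$, that $c\geq 1$, and that a potential $V$ with $\operatorname{trdeg}_KV\ge N-c$ has a nontrivial null field. A quantity is ***bounded*** if it has a bound depending only on $d,M,c$. We assume that $q_1,\dots,q_r$ exceed a sufficiently large bounded number, and we put $L=L_0(d,M,0)$.

Choose a nonempty set $R\subseteq T$ with $|R|\le c$ such that the values of $V$ off $R$ are algebraically independent over $K$. Let $\pi\colon T\to\prod_{a\le r}\mathbb Z/q_a$ be the projection, and give its target the $\ell^\infty$ distance. For an integer $h\ge0$, set
$$c'=cM(2h+3)^d,\qquad\kappa=6d^2c',\qquad D=h+3+(2\kappa+1)(L+1)+2\kappa.$$

For some bounded $h$, the set $\pi(R)$ is covered by at most $c$ cubes of radius $h$ whose centres are more than $2D+1$ apart. To see this, start with $h=0$ and the centres $\pi(R)$. Whenever two centres are too close, discard one and increase $h$ by $2D+1$. This happens fewer than $c$ times.

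Let $\delta(x)$ be the distance from $\pi(x)$ to the nearest centre, and put
$$T_1=\{\delta>h\},\qquad T_2=\{\delta>h+1\}.$$
Then $|T\setminus T_2|\le c'$, and all neighbours of sites in $T_2$ lie in $T_1$.

An ***exterior null field*** is defined as in Definition 2.3, except that $X$ is given only over $T_1$ and (2.4) is imposed only over $T_2$. We allow $V(x)=\infty$, in which case (2.4) means $X(x)=0$.

**Lemma 3.2.** *Every potential in $(\mathbb P^1)^{T_2}$ has a nontrivial exterior null field.*

*Proof.* Let $\mathcal C$ be the set of potentials that have one. The following operations preserve exterior null fields: scaling a row, adding a multiple of the first column to the second, and scaling the second column together with $(v,\nu)$. So a nontrivial field can be normalized by
$$\|\psi\|=\|\chi\|=1,\qquad\langle\psi',\psi\rangle=0,\qquad\|(\psi',\chi',v,\nu)\|=1,$$
with sums taken over the representatives of $T_1$. Conversely, a normalized field is nontrivial. The normalized data form a compact set, and (2.4) is a closed condition in homogeneous coordinates for $V(x)$. Hence $\mathcal C$ is closed in the Euclidean topology.

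The set $T_1$ contains two consecutive layers. By (F1), the given null field restricts to a nontrivial exterior null field. Thus $\mathcal C\cap\mathbb C^{T_2}$ is constructible over $K$ and contains a point whose coordinates are algebraically independent over $K$. It therefore contains a nonempty Zariski open set, and $\mathcal C$ is dense. ∎

We now choose a convenient potential. For $a\le r$, pick $A_a\subseteq\mathbb Z/q_a$ with consecutive gaps between $L+1$ and $2L+2$, and fix $o\in\bar F$.

- A ***junction*** is a site of $A_1\times\dots\times A_r\times\{o\}$.
- The ***grid*** $\mathcal G$ joins junctions that are consecutive in a coordinate direction. It is a product of $r$ cycles. Each edge corresponds to a straight path in $T$, called its ***segment***.
- The ***arm*** of an edge consists of all sites $x$ such that $\pi(x)$ is the projection of an interior site of its segment.

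Let $U\subseteq T_1$ consist of the junctions in $T_1$, the arm sites in $T_1$, and all sites with $h<\delta\le D$. From now on, $V$ denotes a potential that is infinite on $T_2\setminus U$ and algebraically independent over $K$ on $T_2\cap U$. We fix a nontrivial exterior null field $X$ for it.

### 3.3. Supports and currents

A ***line*** of $\mathcal G$ is a cycle parallel to a coordinate axis.

**Lemma 3.3.** *Remove at most $s$ edges from $\mathcal G$, where $s<\min_a|A_a|$. Then there is an intact line in each direction, and one component contains all intact lines and all but at most $s^2$ junctions.*

*Proof.* For each $a$, some slice $\{x_a=\text{const}\}$ of $\mathcal G$ contains no removed edge. These $r$ slices are connected, meet pairwise, and together contain lines in every direction. Every line meets one of them. A junction outside their component lies on a broken line in direction $1$ and on a broken line in direction $2$, and these two lines determine it. ∎

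**Lemma 3.4.** *Let $u\ne0$ be a scalar function over $T_1$ with multiplier $z$ or $z^{-1}$. Suppose that $u$ vanishes off $U$ and that $(H_w+V)u=0$ on $U\cap T_2$. Then $u$ is defined and nonzero at all but at most $4\kappa^2$ junctions.*

*Proof.* Let $S\subseteq U$ be the support, and scale $u$ so that one of its values is $1$. The equations at the sites of $(U\cap T_2)\setminus S$ form a linear system over $K$ for $u|_S$. Let $\varrho$ be its rank. For $x\in S\cap T_2$ we have $V(x)=-(H_wu)(x)/u(x)\in K(u)$. Therefore
$$|S\cap T_2|\le\operatorname{trdeg}_Ku\le|S|-\varrho-1.$$
So $\varrho<c'$, and $S$ contains a site at distance $h+1$ from some centre. Measure distances from this centre.

Call an edge between $S$ and $U\setminus S$ a *cut edge*. By (F2), there are at most $4d^2c'+2dc'\le\kappa$ of them. Hence there is an integer $j$ with
$$h+2+(2\kappa+1)(L+1)\le j<D$$
such that the shell $\Sigma$ of sites at distance $j$ contains no endpoint of a cut edge. The shell lies in $U$, and it is connected because $r\ge2$. So it is contained in $S$ or disjoint from $S$.

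Suppose that it is disjoint. Among the sites of $S$ inside the shell, take $x$ at the largest distance. Let $y$ be its outward neighbour in a coordinate direction that realizes this distance. Then $xy$ is a cut edge, so $y$ lies strictly inside the shell. All other neighbours of $y$ are farther out than $x$ and at distance at most $j$, so $u$ vanishes at them. The equation at $y\in U\cap T_2$ gives $u(x)=0$, a contradiction. Thus $\Sigma\subseteq S$.

Remove from $\mathcal G$ the edges whose segments leave $T_1$ or contain a cut edge. There are at most $2dc'+\kappa\le2\kappa$ of them. By the lower bound on $j$, more than $2\kappa$ lines pass through $\Sigma$. One of these is intact and thus lies in $S$. So does its whole component, and Lemma 3.3 applies. ∎

Let $Z$ be the set of junctions at which $\delta\le D+2L+3$ or $\psi\chi=0$. It is nonempty, and its size is bounded by Lemma 3.4. At the other junctions, and at their lifts to $\Lambda$, put
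$$g=\chi/\psi,\qquad f=\psi'/\psi.$$
By (2.3),
$$g(x+\gamma)=z(\gamma)^{-2}g(x),\qquad f(x+\gamma)=f(x)+v\cdot\gamma.\tag{3.3}$$
An edge of $\mathcal G-Z$ is ***flat*** if $g$ agrees at the two ends of a lift. A junction is ***mixed*** if it meets both a flat and a nonflat edge.

**Lemma 3.5.** *If $z^2=1$ on $\Gamma'$, then the number $\beta$ of mixed junctions is bounded.*

*Proof.* Let $J$ and $E$ be the vertex and edge sets of $\mathcal G-Z$. Let $\partial\subseteq J$ consist of the junctions adjacent to $Z$, and put $b=|\partial|\le2d|Z|$.

On an arm incident to a junction of $J$, the functions $\psi$ and $\chi$ satisfy the same symmetric linear system, since their multipliers on $\Gamma'$ agree and are $\pm1$. This system is invertible, because its diagonal is algebraically independent over $K$. Eliminating the arms gives, for both $u=\psi$ and $u=\chi$,
$$W_i\,u(i)+\sum_{j\sim i}t_{ij}\,u(j)=0\qquad(i\in J\setminus\partial).\tag{3.4}$$
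Here $u(j)$ is evaluated at the lift adjacent to $i$, and $W_i-V(i)$ is a rational function of the potentials on the arms.

The weight $t_{ij}=t_{ji}$ is, up to sign, the entry of the inverse arm matrix that joins the two ends. As a function of the potentials on the arm it is nonzero, as one sees by sending those off the segment to infinity. It tends to zero when all of them tend to infinity, so it is nonconstant. Different arms are disjoint. Hence the $t_e$ for $e\in E$ and the $W_i$ are algebraically independent over $K$. By (3.4), the field $K'=K(\psi|_J,g|_J,(t_e)_{e\in E})$ contains the $W_i$, so
$$\operatorname{trdeg}_KK'\ge|E|+|J|-b.\tag{3.5}$$

For an upper bound, let $J_1$ be the set of junctions that meet a nonflat edge. Let $n_1$ be the number of components formed by the nonflat edges, and $n_0$ the number formed by the flat edges. Isolated vertices are not counted in either case. At most $|J_1|-\beta+b$ junctions of $J$ meet no flat edge. Therefore
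$$\operatorname{trdeg}_K(g|_J)\le n_0+|J_1|-\beta+b.$$

The two equations (3.4) give the conservation law
$$\sum_{j\sim i}t_{ij}\,\psi(i)\psi(j)\big(g(j)-g(i)\big)=0\qquad(i\in J\setminus\partial).\tag{3.6}$$
The coefficient of $t_{ij}$ is $\Gamma$-periodic, antisymmetric in $i$ and $j$, and nonzero exactly on nonflat edges. So, as a linear system for the $t_e$, (3.6) is an oriented incidence matrix with rescaled columns and at most $b$ rows deleted. Its rank is at least $|J_1|-n_1-b$. Hence
$$\operatorname{trdeg}_KK'\le|J|+(n_0+|J_1|-\beta+b)+|E|-(|J_1|-n_1-b).$$
Together with (3.5), this gives $\beta\le n_0+n_1+3b$.

At most $b$ components of each kind meet $\partial$. Consider a component that does not. If it is flat, it has at least two vertices. If it is nonflat, then (3.6) excludes vertices of degree one, so it has at least three. Its mixed vertices separate its other vertices from $Z$ in $\mathcal G$.

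A Cartesian product of two or more cycles is $4$-connected [Sab57]. So the component contains at least two mixed vertices in the flat case, and at least three in the nonflat case. Each mixed vertex lies in one component of each kind. Thus $n_0\le b+\beta/2$ and $n_1\le b+\beta/3$, which gives $\beta\le30b$. ∎

### 3.4. The theorem on null fields

**Theorem 3.6.** *For all $d$ and $c$ there is a number $q_*(d,c)$ with the following property. If $q_1\ge q_*$, $z^2\ne1$ and $\operatorname{trdeg}_KV\ge N-c$, then every null field for $V$ is trivial.*

*Proof.* We may assume that $c\ge1$. We first prove the assertion when, for some $r$, the periods $q_1,\dots,q_r$ exceed a suitable number $Q(d,M,c)$.

*Case $r=1$.* Apply Proposition 3.1 to $L_0(d,M,c)$ consecutive layers. Then $\nu=0$, and by (F1) the relation (R) or (C) holds on all of $\Lambda$. Type (R) would make $\chi$ a nonzero multiple of $\psi$, forcing $z^2=1$. So the field has type (C), and (2.3) gives $v=0$.

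*Case $r\ge2$.* Suppose that a nontrivial null field exists, and let $X$ be the exterior field of §3.2. Each arm of $\mathcal G-Z$, with its two end layers, is a strip as in §3.1, because $X$ vanishes at its neighbours in the other long directions. By Proposition 3.1, $\nu=0$ and each such arm has type (R) or (C).

We find a connected subgraph $\mathcal G'$ of $\mathcal G-Z$ that contains a line in each direction, omits a bounded number of junctions, and has only arms of type (C).

- If $z^2\ne1$ on $\Gamma'$, no arm has type (R). Apply Lemma 3.3 after removing the edges that meet $Z$.
- If $z^2=1$ on $\Gamma'$, also remove the edges that meet a mixed junction. Their number is bounded by Lemma 3.5. In the component $\mathcal G'$ given by Lemma 3.3, either all edges are flat or none is. If all were flat, (3.3) along the intact lines would give $z^2=1$ on $\Gamma$. So none is flat, and no arm has type (R).

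Now $f$ is constant along lifted paths in $\mathcal G'$ and invariant under $\Gamma'$ there. By (3.3), $v=0$, and $f$ equals a constant $s$ on $\mathcal G'$. The functions $\psi'-s\psi$ and $\chi'-s\chi$ are scalar solutions with multipliers $z$ and $z^{-1}$. They vanish at the junctions of $\mathcal G'$, of which there are more than $4\kappa^2$. By Lemma 3.4 they are zero. Thus $X$ is trivial, a contradiction.

It remains to choose $r$. If no $r$ is suitable, then
$$q_r\le Q(d,\,2^pq_{r+1}\cdots q_n,\,c)\qquad\text{for }r=n,n-1,\dots,1.$$
These inequalities bound $q_n,\dots,q_1$ in turn, in terms of $d$ and $c$ alone. ∎

The potentials with a nontrivial null field form a constructible set over $K$. Theorem 3.6 says that its codimension exceeds $c$, so Theorem B follows from Lemma 2.4.

## 4. Generic nondegeneracy

Throughout this section, $V$ is very general and
$$q_1\ge q_0:=\max\{q_*(d,d+1),\,32d^3\}.$$

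### 4.1. The incidence variety at a corner

**Lemma 4.1.** *Let $Q_1,\dots,Q_m$ be quadratic forms on $\mathbb C^e$, all of whose nontrivial linear combinations have rank at least $2m+1$. Then their common zero set is irreducible of dimension $e-m$, and their differentials are independent at its general point.*

*Proof.* The differentials are dependent only on the union of the kernels of the nontrivial combinations. This union has dimension at most $(m-1)+(e-2m-1)=e-m-2$. So the zero scheme is a complete intersection that is smooth in codimension one. By Serre's criterion it is normal [Eis95, Theorem 18.15]. It is a cone, hence connected, and therefore irreducible. ∎

Fix $I\subseteq\{1,\dots,p\}$, and put $m=|I|$ and $w_I=(w_l)_{l\in I}$. We call a real triple $(k,w,\lambda)$ ***$I$-critical*** if all $w_l>0$, $w_l=2$ for $l\notin I$, and $\lambda$ is a simple eigenvalue of $H(k,w)$ whose gradient in $(k,w_I)$ vanishes.

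**Proposition 4.2.** *Let $(k,w,\lambda)$ be $I$-critical, where $k$ is a corner. Then the Hessian of $\lambda$ in $(k,w_I)$ is invertible, and $w_l\ne2$ for $l\in I$.*

*Proof.* The matrix $H(k,w)$ is real. Take a real eigenvector $\psi$ with one value equal to $1$. Criticality in $w_I$ says that $\psi$ lies in
$$Y=\{u\in\mathbb C^N:Q_l(u)=0\text{ for }l\in I\},\qquad Q_l(u)=\sum_{x\in T}u(x)u(\sigma_lx).$$
A nontrivial combination $\sum\alpha_lQ_l$ has rank at least $N/2$. Indeed, its eigenvalues are the sums $\sum\pm\alpha_l$, each sign pattern has the same multiplicity, and at most half of the sums vanish.

**Step 1: The pair $(\psi,w_I)$ is generic.** Let $S$ be the support of $\psi$. Let $\mathcal E$ be the space of vectors supported on $S$ that satisfy the eigenvalue equation off $S$. It is defined over $\mathbb Q(w)$ and has dimension $|S|-\varrho$, where $\varrho$ is the rank of these equations. On $S$ we have
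$$V-\lambda=V_{\psi,w}:=-H_w\psi/\psi.$$
Since $Y\cap\mathcal E$ is a cone and $\psi$ is normalized,
$$|S|\le\operatorname{trdeg}_{\mathbb Q}(\psi,w,\lambda)\le m+\dim(Y\cap\mathcal E).\tag{4.1}$$
In particular $\varrho\le m$. By (F2), at most $4d^3$ edges join $S$ to its complement.

Consider a layer $\{x_1=j\}$ that is not contained in $S$. If it meets $S$, it contains one of these edges. Otherwise, by (F1), one of these edges joins it to the next layer. So there are at most $4d^3$ such layers, and $\mathcal E$ has codimension at most $4d^3N/q_1+d$ in $\mathbb C^N$. Each nontrivial combination of the $Q_l$ therefore has rank at least
$$N/2-8d^3N/q_1-2d\ge2m+1$$
on $\mathcal E$. Lemma 4.1 gives $\dim(Y\cap\mathcal E)=|S|-\varrho-m$.

By (4.1), $\varrho=0$. Hence $S=T$, and equality holds throughout (4.1). Thus $([\psi],w_I)$ is a generic point, over $\mathbb Q$, of the irreducible variety $\mathbb P(Y)\times\mathbb C^m$. In particular, $w_l\ne2$ for $l\in I$.

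**Step 2: The Hessian in $w_I$.** The eigenvalue is even about the corner, so the Hessian splits into a block in $k$ and a block in $w_I$. Suppose that the latter is singular. Lemma 2.2 gives a direction $\dot w\ne0$ in which all $\rho_x$ are stationary. The eigenvector is real and nowhere zero, so its normalization is stationary too. Differentiating the eigenvalue equation gives $\sum_l\dot w_l\,\psi\circ\sigma_l=0$. The differentials of the $Q_l$ are then dependent at $\psi$, contrary to Step 1 and Lemma 4.1.

**Step 3: The Hessian in $k$.** For $u\in Y$ without zeros, let $\Phi_{u,w}(k')$ be the determinant of $H_w+V_{u,w}$ at quasimomentum $k'$. For $u=\psi$, its Hessian at $k'=k$ is a nonzero multiple of $\operatorname{Hess}_k\lambda$. The determinant of $\operatorname{Hess}\Phi_{u,w}(k)$ is a rational function of $(u,w_I)$ over $\mathbb Q$. By Step 1, it suffices to find one pair at which it is nonzero. We take all $w_l=2$.

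First let $p=0$. Let $S_0$ be the union of the $n$ coordinate circles through the origin of $T$. Choose a general real function $\phi$ with multiplier $z$, and put $u(x)=\varepsilon^{\operatorname{dist}(x,S_0)}\phi(x)$, using the graph distance.

As $\varepsilon\to0$, the potential $V_{u,w}$ tends to infinity off $S_0$. On $S_0$ it tends to the potential for which $\phi$ is a solution on the graph $S_0$. After division by the diverging values, $\Phi$ tends to the determinant on $S_0$. This has the form
$$B_0+\sum_{a=1}^nB_a\cos(q_ak'_a),\qquad B_a=\pm2\prod_{b\ne a}\Delta_b,$$
where $\Delta_b$ is the determinant on the $b$-th circle with the origin removed.

If $\Delta_b=0$, there is a nonzero solution on the lifted circle that vanishes at two consecutive lifts of the origin. Constancy of its Wronskian with $\phi$ gives $\sum1/(\phi(x)\phi(x+e_b))=0$, summed around the circle. This fails for general $\phi$. So the limiting Hessian is diagonal and invertible, and a small $\varepsilon$ gives the required function $u_0$.

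For $p>0$, take this $u_0$ and a real function $u_1$ with multiplier $z$ that is orthogonal to it and has no zeros. For $s\in\{0,1\}^p$ with $|s|$ entries equal to $1$, put
$$u(x,s)=\varepsilon^{|s|}u_{|s|\bmod2}(x).$$
Then $u\in Y$. As $\varepsilon\to0$, the potential tends to infinity for $s\ne0$, and to the potential of $u_0$ for $s=0$. The same limit argument reduces the claim to the case $p=0$. ∎

### 4.2. The main theorem on spectral edges

**Proposition 4.3.** *The conclusion of Proposition 4.2 holds at every $I$-critical triple.*

*Proof.* Suppose that it fails at a triple where $k$ is not a corner. By Lemmas 2.2 and 2.4, the potential $V-\lambda$ has a nontrivial null field. The list $z,w,\lambda$ has at most $d+1$ entries, so $\operatorname{trdeg}_K(V-\lambda)\ge N-d-1$. This contradicts Theorem 3.6. ∎

**Theorem 4.4.** *If $\max_aq_a\ge q_0$, then both assertions of Theorem A hold outside a proper algebraic subset of $\mathbb R^N$.*

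*Proof.* Simplicity is Lemma 2.1. The potentials that violate nondegeneracy form a semialgebraic set, so it suffices to prove nondegeneracy for very general $V$.

Take a critical point of a simple eigenvalue in the original quasimomenta, and define $w$ by (2.1). By evenness we may assume that $0\le w_l\le2$. Let $I=\{l:0<w_l<2\}$.

If some weights vanish, $H(k,w)$ is a direct sum of operators of the same kind, with those binary coordinates frozen. The eigenvalue belongs to exactly one summand, whose potential is again very general. If no weight vanishes, take the whole operator as this summand. For $l\in I$ the map $k_l\mapsto w_l$ is a local diffeomorphism, so we obtain an $I$-critical triple of the summand.

For $l\notin I$, the eigenvalue is even in $k_l$ about the critical point. Hence the Hessian consists of one block in $(k,w_I)$ and a $1\times1$ block for each $l\notin I$. The first block is invertible by Proposition 4.3.

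If $w_l=2$, then $\partial^2\lambda/\partial k_l^2=-2\,\partial\lambda/\partial w_l$. Were this zero, the triple would be $(I\cup\{l\})$-critical with $w_l=2$, which Proposition 4.3 excludes.

If $w_l=0$, let $H'$ be the summand obtained by flipping the $l$-th coordinate, and let $V'$ be its potential. For the unit eigenvector $\psi$, second-order perturbation theory gives
$$\frac{\partial^2\lambda}{\partial k_l^2}=4\,\frac{\partial^2\lambda}{\partial w_l^2}=-8\,\big\langle(H'-\lambda)^{-1}(\psi\circ\sigma_l),\,\psi\circ\sigma_l\big\rangle.$$
The critical triple is nondegenerate in its own summand. So $z$, $w$, $\lambda$ and the entries of the spectral projection onto $\psi$ are algebraic over the field generated by the potential of that summand. The right-hand side is thus a rational function of $V'$ over the algebraic closure of this field. It is not identically zero, since it is asymptotic to $-8/t$ when $V'\equiv t\to\infty$. The values of $V'$ are algebraically independent over this field, so the block is nonzero.

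The Hessian is therefore invertible. At a spectral edge it is also semidefinite, hence definite. The points that attain the edge are then isolated, and they are finite in number by compactness. ∎
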